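# Lagrangian cobordisms, Thom spectra and wrapped Fukaya categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the stable ∞-category of Lagrangian cobordisms of Nadler and Tanaka. For a cotangent bundle with conic isotropic support it is, up to idempotent completion, a category of compact sheaves with coefficients in a Thom spectrum. For graded Pin branes this spectrum is $MSO$. For stably polarized Weinstein manifolds we deduce their conjecture that Lagrangian cobordisms recover the partially wrapped Fukaya category after base change.

## 1. Introduction

Nadler and Tanaka [NT] attach a stable ∞-category $\mathsf{Lag}_\Lambda(M)$ to an exact symplectic manifold $M$ and a closed subset $\Lambda$. Its objects are branes in $M\times T^*\mathbb R^n$. Its morphisms are embedded Lagrangian cobordisms that are non-characteristic for $\Lambda$. Let $\mathcal E$ be the endomorphism ring spectrum of the point in $\mathsf{Lag}_{pt}(pt)$. They conjectured [NT, §§1.3, 1.4, 1.6]:

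1. $\mathcal E$ is connective, with $\pi_0=\mathbb Z$ for graded Pin branes and $\pi_0=\mathbb Z/2$ without Pin structures.
2. For a cotangent bundle, $\mathsf{Lag}$ is a category of perfect constructible sheaves of $\mathcal E$-modules.
3. After base change from $\mathcal E$, $\mathsf{Lag}_\Lambda(M)$ becomes the partially wrapped Fukaya category.

The best previous results are Tanaka's. He constructed an exact pairing with the Fukaya category, and hence a map $\mathcal E\to H\mathbb Z$ [T1]. He also proved that cocores and linking disks generate $\mathsf{Lag}$, and stated (3) over $\mathbb Z$ [T2]. Sheaf quantizations of individual branes were constructed in [G, JT, Li]. To our knowledge, neither the connectivity of $\mathcal E$ nor the group $\pi_0\mathcal E$ was known, and the morphism spectra had not been computed in any nonzero case.

Fix a connected space $B$ with a map $B\to U/O$. A *$B$-structure* on a Lagrangian is a lift of its stable Gauss map to $B$. Let $R_B$ be the Thom ring spectrum of $\Omega B\to\Omega(U/O)\simeq\mathbb Z\times BO$.

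**Theorem A.** Let $X$ be a manifold. Let $\Lambda\subset T^*X$ be closed, conic and isotropic, with compact projection to $X$. Sheaf quantization defines an exact, fully faithful functor
$$Q:\mathsf{Lag}^B_\Lambda(T^*X)\longrightarrow \mathrm{Sh}_{-\Lambda}(X;R_B)^c,$$
and every object of the target is a retract of an object in the image.

The target consists of the compact objects among sheaves of $R_B$-modules microsupported in $-\Lambda$. "Isotropic" means a countable union of submanifolds on which the Liouville form vanishes.

**Theorem B.** There is an equivalence of ring spectra $\mathcal E\simeq R_B$. In each of the following cases $\mathsf{Lag}^B_{pt}(pt)\simeq\mathrm{Perf}(\mathcal E)$.

| Brane structure | $B$ | $\mathcal E$ |
|---|---|---|
| nullhomotopy of the Gauss map | point | $\mathbb S$ |
| grading and Pin structure | 2-connected cover of $U/O$ | $MSO$ |
| grading | universal cover of $U/O$ | $MO$ |

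**Theorem C.** Let $M$ be a stably polarized, real analytic Weinstein manifold of finite type. Let $\mathfrak f$ be a stop whose relative core $\Lambda$ is subanalytic and isotropic. Use graded Pin branes, with background data given by the polarization. Then the idempotent completion $\mathsf{Lag}_\Lambda(M)^\natural$ is $MSO$-linear, and
$$\mathsf{Lag}_\Lambda(M)^\natural\otimes_{MSO}\mathbb Z\simeq\mathrm{Perf}\,\mathcal W(M,\mathfrak f).$$

Theorem B proves (1). Theorems A and C prove (2) and the stably polarized case of (3), up to idempotent completion. For example, let $X$ be closed and connected, with $\Lambda$ the zero section. Then a cotangent fibre has endomorphism ring $R_B\wedge\Omega X_+$. The analyticity in Theorem C can be achieved by perturbation [GPS2, §1.3].

**Scope.** Nadler and Tanaka leave the behaviour of branes at infinity as a choice [NT, §2.3]. Our theorems concern the class fixed in §2, which contains all conical branes disjoint from the stop. The equivalence in Theorem C passes through sheaves, and we do not compare it with the pairing of [T1]. We do not treat Weinstein manifolds without a stable polarization.

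**Method.** We show that each object lies in the image of *some* section of $Q$. This forces $Q$ to be fully faithful. To find a section, we attach to a brane a sheaf *with coefficients in the cobordism category itself*. Microlocal sheaf theory classifies such sheaves by twisted local systems on the brane. Surgery, performed away from $\Lambda$, makes the brane homotopy equivalent to $B$. A twisted local system on $B$ is precisely a functor out of $R_B$-modules.

We use the doubling trick of Viterbo and Guillermou [V, G, NS], and Viterbo's idea of building a sheaf by testing against graphs. The surgery step is modelled on Kreck's [Kr].

## 2. The cobordism category

### 2.1 Branes

Let $M$ be a cotangent bundle or a stably polarized Liouville manifold. Write its Liouville flow as $p\mapsto\beta p$ for $\beta>0$. On Euclidean cotangent factors this flow is fibre dilation.

Put $\Lambda_n=\Lambda\times\mathbb R^n\subset M\times T^*\mathbb R^n$, and let $N_\delta$ be its $\delta$-neighbourhood in the product metric. We use a metric on $M$ that is conical at infinity. It has the following property:

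> **(M)** For each $\delta$ there is $\delta'$ such that $\beta p\in N_{\delta'}$ and $\beta\ge1$ imply $p\in N_\delta$. If $M=T^*X$, then $N_\delta$ lies over a compact subset of $X$ for small $\delta$.

Theorem A uses no other property of the metric.

**Definition 2.1.** A *tube* for a Lagrangian $L$ is a complete metric on $L$ together with a proper symplectic embedding $\iota$ of a closed codisc bundle $D^*_\varepsilon L$, extending the inclusion. Two tubes are identified if the metrics are bi-Lipschitz and the embeddings agree for some smaller $\varepsilon$. A *brane* is a properly embedded exact Lagrangian with a primitive, a $B$-structure and a tube.

Conditions on tubes and on $N_\delta$ are required for sufficiently small $\varepsilon$ and $\delta$. Conical Lagrangians have tubes, and tubes are preserved by products and by all symplectomorphisms. The definition excludes two sheets that approach each other at infinity with finite area between them.

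Gauss maps are measured against the vertical polarization in Euclidean directions. A zero-section factor is joined to the vertical through lines of positive slope.

As in [NT], a $k$-simplex is a collared, factorized brane over $C(k)=[0,1]^{k-1}\times[0,k]$. All the data are collared. Let $t$ be the last coordinate and $\tau$ its momentum. The simplex is *non-characteristic* if $\tau$ is bounded below on the part of its tube over $N_\delta$. These simplices, stabilized by cotangent fibres, form an ∞-category $\widehat{\mathsf{Lag}}_\Lambda(M)$.

An object is *finite* if its tube meets $N_\delta$ in a relatively compact set. We let $\mathsf{Lag}_\Lambda(M)$ be the full subcategory of finite objects.

**Theorem 2.2** ([NT, §§4–7]). The category $\widehat{\mathsf{Lag}}_\Lambda(M)$ is stable, and its loop functor changes only the tangential structure. A brane whose tube misses $N_\delta$ is zero. The fibre of $P:L_0\to L_1$ is
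$$\mathrm{Fib}(P)=\widetilde P+\kappa(s)\,ds.$$
Here $t$ has become a stabilizing coordinate $s$, and $\widetilde P$ is $P$ extended by its collars to $(-1,2)$. The function $\kappa\le0$ vanishes on $[0,1]$ and tends to $-\infty$ at both ends. The fibre square does not depend on $\Lambda$.

We explain why their proof applies to our class. It builds simplices from given ones by three kinds of operation:

- gluing along collars, products, and pullback along trivial fibrations;
- isotopies of the Euclidean coordinates, and Hamiltonian isotopies of Euclidean factors;
- *carving*, which adds $dh$ for a function $h$ that blows up in collared directions.

All three carry $B$-structures along, and the first two carry tubes along. Near a carved boundary the brane is $P'\times\mathrm{graph}(dh)$. Give the second factor the translated cotangent tube for the metric $g_{\rm eucl}+dh^2$, with one such term for each logarithmic summand of $h$. This tube is complete and proper. On it each summand contributes momentum $(1+O(\varepsilon))dh+O(\varepsilon)$. So the inequalities that make their simplices non-characteristic also hold on the tubes.

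We define functors below by their effect on simplices and faces. They send identities to equivalences, which suffices [T3]. Throughout, $r(t)$ is a smooth step function from $0$ to $1$, with $r'>0$ wherever $0<r<1$.

### 2.2 Equivalences and excision

Let $M=T^*X$ and $Y=X\times\mathbb R^n$. A collared, factorized function $G$ on $Y\times C(k)$ with $\partial_tG\ge0$ acts on simplices by $P\mapsto P+dG$. The choices of $G$ with given boundary values form a nonempty convex set. We therefore obtain a functor
$$\widehat{\mathsf{Lag}}_{T^*Y}(T^*Y)\times(C^\infty(Y),\le)\to\widehat{\mathsf{Lag}}_{T^*Y}(T^*Y),\qquad(L,g)\mapsto L+dg.$$
We compose it with the exact functor to $\widehat{\mathsf{Lag}}_\Lambda(M)$.

If $g$ is bounded, then $L+dg\simeq L$, because reversing the interpolation gives an inverse. For functions of the stabilizing coordinates this holds for any $M$.

**Lemma 2.3.**

(a) If $\tau$ is bounded on the tube of $P$ over $N_\delta$, then $P$ is an equivalence.

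(b) $\mathsf{Lag}_\Lambda(M)$ is a stable subcategory.

(c) If $\rho_1,\rho_2\ge0$ are functions on $Y$ with disjoint supports, the square with vertices $L+d(i\rho_1+j\rho_2)$, $i,j\in\{0,1\}$, is cartesian.

*Proof.* The function $s$ is bounded on $(-1,2)$, so $\mathrm{Fib}(P)\simeq\mathrm{Fib}(P)+C\,ds$ for every constant $C$.

For (a), take $C\ll0$. The $s$-momentum is then at most $-1$ over $N_\delta$, so the fibre is zero.

For (b), take $C\gg0$. For $s\in[0,1]$ the $s$-momentum is at least $1$ over $N_\delta$. The rest of the fibre consists of two products $L_i\times(\text{curve})$. So the fibre is finite if $L_0$ and $L_1$ are.

For (c), let $P$ be the map $L\to L+d\rho_1$. Adding $d\rho_2$ is an autoequivalence of $\widehat{\mathsf{Lag}}_{T^*Y}(T^*Y)$ that receives a natural transformation from the identity. So the induced map of fibres is the cobordism $(\mathrm{Fib}(P)-ds)+d(r(t)\rho_2)$. Over the support of $\rho_2$ its $s$-momentum is $\kappa-1\le-1$. It is therefore trivial near the zero section, and (a) applies. ∎

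### 2.3 Cylindrical branes and doubles

For a tube of $L$, write $\iota^*\lambda=p\,dq+dF$, where $F$ extends the primitive. Let $\beta\ge1$ be a function of parameters $v$, with momenta $\nu$. Then
$$(q,p;v,\nu)\longmapsto\big(\beta\cdot\iota(q,p/\beta);\ v,\ \nu+F(q,p/\beta)\,d\beta\big)\tag{1}$$
is a proper exact symplectic embedding of $\{|p|\le\varepsilon\beta\}$. Indeed, it pulls the Liouville form back to $p\,dq+\nu\,dv+d(\beta F)$. It therefore transports branes with their tubes.

Identify the symplectization of $J^1Y$ with $T^*(Y\times\mathbb R_{w>0})$ by $(y,p,z;w)\mapsto(y,wp;w,z)$. For $L\subset T^*Y$ and $\beta=w$, the map (1) is the symplectization of the strict contact embedding $(q,p,z)\mapsto(\iota(q,p),z+F(q,p))$.

Call a brane *cylindrical* if it lies in $\{w\ge2\}$, is proper over the base, and for $w\ge3$ is the cone on a Legendrian $K\subset J^1Y$, with primitive $wz$. Adding $d(wg)$ translates $K$ by $j^1g$. In this expression $w$ is understood to be modified to a positive function on $\{w<1\}$.

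Before translation or transport by (1), all our cylindrical branes and cobordisms are empty, or are products with the zero section, outside a compact subset of $Y$. We give them tubes that are scale-invariant for large $w$, and are products at infinity in $Y$ and in the collars. The metric is a product with $dw^2$ for large $w$. Modulo these symmetries the brane is compact. So the relative Weinstein neighbourhood theorem provides such tubes, and extends those given on the ends of a cobordism.

Put $\Sigma=\Lambda_n\times\{z=0\}\subset J^1Y$.

**Lemma 2.4.** Suppose that the part of a cylindrical cobordism over $N_\delta$ is trivial outside a compact set $A\subset Y$. If its Legendrian misses $\Sigma\times T^*\mathbb R_t$ over $A$, then the cobordism is an equivalence.

*Proof.* Suppose $w$ were unbounded on the tube over $A$ and $N_\delta$, for all $\varepsilon$ and $\delta$. Dividing by $w$ and using (M), we would obtain a limit point of the Legendrian in $\Sigma\times T^*\mathbb R_t$. Hence $w$ is bounded there, and so is $\tau$. Apply Lemma 2.3(a). ∎

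Fix a function $b(w)$ with $b(2)=0$, with $b'>0$ for $w<3$, and with $b=1$ for $w\ge3$. Let $c:N\to[0,\infty)$ be a function on a manifold, with $1$ a regular value and $W=\{c\le1\}$ compact. For $a>0$, let $D(c)\subset T^*(N\times\mathbb R_w)$ be the Lagrangian whose Legendrian lift has front
$$u=\pm\,a\,w\,\big(b(w)-c(q)\big)^{3/2}.$$
It is embedded, because $\partial_wu$ has opposite signs on the two sheets. It is cylindrical and homotopy equivalent to $W$. When $N$ is a point and $c=0$, it is a U-shaped curve $U$ with legs at $z=\pm a$.

Let $\Theta\subset J^1N$ be the compact set swept out by the projection of $D(c)$ as $a$ decreases to $0$. A *double of $W$ in $J^1Y$* is the image of $D(c)$ under a strict contact embedding into $J^1Y$ of a neighbourhood of $\Theta$. Its Legendrian is isotopic to the usual thin cusp double of $W$.

## 3. Sheaf quantization

### 3.1 Results used

Sheaves take values in spectra, or in a compactly generated stable category $\mathcal D$. Let $\zeta$ be the momentum dual to $z$, and let
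$$\mathcal T(Y)=\mathrm{Sh}(Y\times\mathbb R_z)/\mathrm{Sh}_{\{\zeta\le0\}}$$
be the Tamarkin category, realized as the left orthogonal of $\mathrm{Sh}_{\{\zeta\le0\}}$.

An object has a microsupport $ss(F)\subset J^1Y$, normalized by $ss(1_{\{z\ge g\}})=j^1g$. This normalization reverses the sign of ordinary covectors on $Y$. Write $\mathcal T_K$ for the objects with $ss\subset K$. Translation by a function $g$ is denoted $T_g$, and there are continuation maps $T_gF\to T_{g'}F$ for $g\le g'$.

We use the basic estimates of [KS] and the following results.

**(S1)** [GKS] Compactly supported contact isotopies act on $\mathcal T(Y)$. A nonnegative isotopy has a continuation map $F\to F'$, which is a microlocal isomorphism outside the support of the Hamiltonian. It induces an isomorphism on $\mathrm{Hom}(-,G)$ if the isotopy keeps $ss(F)$ disjoint from $ss(G)$.

**(S2)** (Sato's triangle; [KS, §§4.3–4.4, 6.7], see also [KL].) Suppose $F$ has compact support, and its microsupport off the zero section lies in $\{\zeta>0\}$. Then there is a fibre sequence
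$$\operatorname*{colim}_{c\downarrow0}\mathrm{Hom}(T_cF,G)\to\mathrm{Hom}(F,G)\to\Gamma(J^1Y;\mu hom(F,G)).$$

**(S3)** [NS, J] Microsheaves on a smooth Legendrian $L$ are the sections of the pullback, by the Gauss map, of a local system of categories $\mathfrak m$ on $U/O$. This description is compatible with restriction, contact isotopy and products. The system $\mathfrak m$ is classified by the delooped $J$-homomorphism. Microlocalization along $L$ preserves limits and colimits.

For a space $W$ over $U/O$, put $\mathcal A_W=\operatorname{colim}_W\mathfrak m^{-1}$. Then $\mu sh(L;\mathcal D)=\mathrm{Fun}^L(\mathcal A_L,\mathcal D)$. Moreover $\mathcal A_B=\mathrm{Mod}(R_B)$ [CCRY, §7], which fixes our sign for $\Omega(U/O)\simeq\mathbb Z\times BO$. A $B$-structure on $L$ thus gives a microsheaf of $R_B$-modules, namely $\mathcal A_L\to\mathcal A_B$.

**(S4)** (Antimicrolocalization; [NS, §7], [GPS2, §7].) Let $K$ be the Legendrian of a double of $W$, where every component of $W$ has boundary. Microlocalization along the lower sheet is an equivalence $\mathcal T_K\simeq\mu sh(W)$. If $W$ has closed components, it is still essentially surjective.

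**(S5)** [Z] We have $\mathrm{Sh}_\Lambda(X)^\vee=\mathrm{Sh}_{-\Lambda}(X)$ and $\mathcal T_{(-\Lambda)\times K}(X\times Y)=\mathrm{Sh}_\Lambda(X)\otimes\mathcal T_K(Y)$.

**(S6)** ([KS, §§3.5, 5.2], [GV, §3].) Via $\Gamma_c$, sheaves with $\zeta\ge0$ are the same as cosheaves on the upward-closed open subsets of $Y\times\mathbb R$. For such a sheaf, $ss(F)$ misses an open set $\Omega$ if $\Gamma_c(\{z>h_t\};F)$ is constant along all monotone families $h_t$ of the following kind: $h_t$ is independent of $t$ outside a compact set $A$, and $j^1h_t(A)\subset\Omega$.

### 3.2 Quantizing a brane

The next proposition extends results of [G, JT, Li] to our class.

**Proposition 3.1.** Let $L\subset T^*Y$ be an exact Lagrangian with a tube, and let $\hat L$ be its Legendrian lift.

(a) Suppose $F\in\mathcal T_{\hat L}$, and $ss(G)$ meets $(\text{tube})\times\mathbb R$ only inside $\hat L$. Then $\mathrm{Hom}(F,G)=\Gamma(\hat L;\mu hom(F,G))$.

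(b) Microlocalization $\mu:\mathcal T_{\hat L}\to\mu sh(\hat L)$ is an equivalence.

*Proof.* The tube embeds $D^*_\varepsilon L\times\mathbb R\subset J^1L$ properly in $J^1Y$.

(a) By completeness there are compactly supported functions $0=h_0\le h_1\le\cdots$ on $L$, with $|dh_j|<\varepsilon$, tending to $+\infty$ locally uniformly. By (S1) we obtain maps $F=F_0\to F_1\to\cdots$ with $ss(F_j)\subset j^1h_j$. By properness these sets leave every compact set, so $\operatorname{colim}F_j=0$. Hence $F=\operatorname{colim}F_j'$, where $F'_j=\mathrm{fib}(F\to F_j)$.

For $c>0$ the translated isotopy keeps $ss(T_cF)$ away from $ss(G)$. So $\mathrm{Hom}(T_cF'_j,G)=0$. Now (S2) gives
$$\mathrm{Hom}(F'_j,G)=\Gamma(J^1Y;\mu hom(F'_j,G)).$$
On each relatively compact open set, $\mu hom(F'_j,G)$ equals $\mu hom(F,G)$ for large $j$. Taking the limit proves (a).

(b) By (a), $\mu$ is fully faithful. It has a left adjoint, and it suffices to show that this adjoint is conservative.

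Let $m\ne0$ be a microsheaf. Choose $a_j\to\infty$. Choose proper functions $c_j\ge0$ on $L$, with $|dc_j|\le\varepsilon/(3a_j)$, that vanish on an exhausting sequence of compact sets. The Legendrians of the doubles $D(c_j)$ of height $a_j$, translated up by $a_j$, lie in $D^*_\varepsilon L\times\mathbb R$. On any compact subset of $J^1Y$ they eventually coincide with $\hat L$.

By (S4) they carry sheaves $E_j$ that microlocalize to $m$ over the interior of $\{c_j=0\}$. Then $E=\prod E_j/\bigoplus E_j$ lies in $\mathcal T_{\hat L}$, and $\mu E=\prod m/\bigoplus m$. The diagonal $m\to\mu E$ is injective on the homotopy groups of stalks, so it is nonzero. Hence the left adjoint does not kill $m$. ∎

### 3.3 The functor $Q$

Put $\mathcal C=\mathrm{Sh}_{-\Lambda}(X;R_B)$, and let $\ell$ be the left adjoint to its inclusion in $\mathrm{Sh}(X;R_B)$.

Extend a $k$-simplex $P$ to $\mathbb R^k$ by its collars. By (S3) and Proposition 3.1 it has a canonical quantization
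$$F_P\in\mathcal T(X\times\mathbb R^n\times\mathbb R^k;R_B).$$
By uniqueness, $F_P$ restricts in the collars to the quantizations of the faces. Stabilizing $P$ multiplies $F_P$ by a skyscraper sheaf.

Let $\pi$ forget $\mathbb R^n$. Then $G_P=\ell\pi_!F_P$ is a $\mathcal C$-valued sheaf on $\mathbb R^k\times\mathbb R$, unchanged by stabilization. Define $\Gamma(P)=\Gamma(C(k)\times\mathbb R;G_P)$.

*Restriction from $\Gamma(P)$ to the initial vertex is an isomorphism.* To see this, choose $T$ with $\tau>-T$ on the tube over $N_\delta$, and use the coordinate $z+Tt$ in place of $z$. Let $O$ be an open set in the variables other than $t$, and let $E\in\mathcal C$. By adjunction,
$$\mathrm{Hom}\big(\Gamma_c(O\times(0,k];G_P),E\big)=\mathrm{Hom}(F_P,H),$$
where $H$ is the external Hom from $1_{O\times(0,k]}$ to $\pi^!E$. We have $ss(H)\subset\Lambda_n\times\{\tau\le-T\}$, and this set misses the tube. By Proposition 3.1(a) the Hom vanishes. So the proper pushforward of $G_P\otimes1_{\{0<t\le k\}}$ along $t$ is zero. This proves the claim, since $G_P$ is constant in the cube directions at $t=0$.

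The time parametrization, and the position of a face in its trivial directions, are convex choices along which the sheaves are constant. Thus $\Gamma$ is a contravariant functor on the category of simplices, and it inverts the maps that preserve the initial vertex. By [Ci, §7.3] it descends to a functor
$$Q:\widehat{\mathsf{Lag}}_\Lambda(T^*X)\to\mathcal C.$$

For the simplices $L+dG$ of §2.2, continuation from the initial vertex inverts this restriction. Hence, naturally in $g$,
$$Q(L+dg)=\Gamma(\mathbb R;\ell\pi_!T_gF_L)=\lim_{u\to+\infty}(\ell\pi_!T_gF_L)_u.\tag{2}$$

*The functor $Q$ is exact.* Clearly $Q(\emptyset)=0$. By (2), $Q$ sends the squares of Lemma 2.3(c) to cartesian squares, because the squares of sheaves are cartesian locally on $Y$.

Apply this to $L\times\mathrm{graph}\,d(-s^2)$. Take $\rho_1$ and $\rho_2$ supported in $s\le-1$ and $s\ge1$ respectively, each equal to $2s^2$ near its infinite end. The two middle vertices are zero, since a bounded change makes the function's derivative stay away from $0$. The last vertex is equivalent to $L$. So $Q$ commutes with loops, and it is exact [HA, 1.4.2.13].

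## 4. A normal form

**Proposition 4.1.** Every finite object of $\widehat{\mathsf{Lag}}_\Lambda(T^*X)$ is equivalent to one of the form $(X\times D)+d(wG)$, where:

- $D$ is a double of a compact manifold $W$ in $J^1\mathbb R^m$, with Legendrian $K$, and the $B$-structure is pulled back from $D$;
- $G\ge0$ is a function on $X\times\mathbb R^m$, and $(X\times K)+j^1G$ misses $\Sigma$.

If $B$ is a finite complex, we may also arrange that $W\to B$ is a homotopy equivalence.

We use the following lemma twice.

**Lemma 4.2.** Write $X\times\mathbb R^n=Z\times Y$, where $Z$ is a point or $X$. Let $L\subset T^*Y$ be a brane, and suppose $L_G=(Z\times L)+dG$ is finite. Then there is a proper function $c_0\ge0$ on $L$ with the following property.

Let $\chi:\mathbb R^k\to[0,2]$ be radial, zero near the origin, equal to $2$ outside a ball, and without critical values in $(0,2)$. Let $D$ be the double obtained from $D(c_0+\chi)$ by using the tube of $L$ and translating by $j^1(C|s|^2)$. For $C\gg0$,
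$$L_G\simeq(Z\times D)+d(wG),$$
and the Legendrian of the right side misses $\Sigma$.

*Proof.* Choose a compact set $L_0\subset L$ and a constant $A$ such that the part of the tube of $L_G$ in $N_\delta$ lies over $L_0$ and satisfies $|F+G|\le A$. Put $a=A+3$. By completeness there is a proper $c_0\ge0$, zero near $L_0$, with $|dc_0|\le\varepsilon/(3a)$ and with $1$ a regular value. Let $c$ be $c_0+\chi$, flattened above the value $3/2$ so that it is constant outside a compact set.

Both $\mathrm{graph}\,d(C|s|^2)$ and the curve $U$ are Hamiltonian isotopic to cotangent fibres, through isotopies that keep the ends away from the zero section. Hence
$$L_G\simeq L'\times U,\qquad L'=L_G\times\mathrm{graph}\,d(C|s|^2).$$
The tube of $L'$ extends over all of $T^*\mathbb R^k$ in the $s$-directions. Using this extended tube in (1), form two successive cobordisms:

1. Transport $Z\times L\times\mathbb R^k\times U\times\mathbb R_t$, with $\beta=1-r(t)+r(t)w$.
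2. Transport $Z\times D(r(t)c)$, with $\beta=w$, where $t$ is treated as a base variable.

The second lies in the domain of (1), because its momentum along $L$ is at most $\tfrac32aw|dc_0|\le\varepsilon w/2$. Both cobordisms retract onto their incoming ends, so the $B$-structure extends over them.

Consider a point of either tube over $N_{\delta'}$. By (M), the underlying point of the extended tube of $L'$ lies in $N_\delta$. So it lies over $L_0$, and $|F+G|\le A$. Its $s$-momentum is $2Cs+O(1)$, uniformly in $C$, so $|s|=O(1/C)$. For large $C$ it follows that $c$ vanishes near the point, and that $C|s|^2\le1$.

The $z$-coordinate of the point is nearly zero. By (1), its $U$-component therefore has $|z|\le A+2<a$, so $w$ is bounded. These points thus form a relatively compact set modulo the collars. Lemma 2.3(a) applies, and the final Legendrian misses $\Sigma$. ∎

*Proof of Proposition 4.1.* We may represent the object by a nonempty brane $L\subset T^*Y$, with $Y=X\times\mathbb R^n$.

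**Step 1: moving the brane into Euclidean space.** Embed $X$ properly in $\mathbb R^k$, and let $\varpi$ be the nearest-point projection on a tubular neighbourhood. Apply Lemma 4.2 with $Z$ a point, $G=0$, and $\chi=2$ outside a very small ball.

Let $\mathcal Z\subset J^1(Y\times\mathbb R_\rho)$ be the Legendrian which, in the chart given by the tube of $L$, has front $\pm a(\rho-c_0)^{3/2}$ for $\rho\le1$. Let $p:E\to Y$ be a submersion. Let $\phi\ge0$ be a function on $E$ whose derivative along the fibres of $p$ is nonzero on $\{0<\phi\le1\}$. Pull $\mathcal Z$ back along
$$(e,w)\mapsto\big(p(e),\,b(w)-\phi(e)\big),$$
and multiply the front by $w$. Call the resulting Lagrangian $D[p,\phi]$. Since $\mathcal Z$ is homotopy equivalent to $\{c_0\le1\}$, it has a $B$-structure, which we pull back.

The Lagrangian $D[p,\phi]$ is embedded. Where $\phi=0$, it is the pullback by a submersion of the embedded double $D(c_0)$. Where $\phi>0$, the momentum along the fibres of $p$ determines the $\rho$-momentum, and then the other coordinates determine the point of $\mathcal Z$.

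We suppress the factor $\mathbb R^n$ and use coordinates $(x,s)\in X\times\mathbb R^k$. Consider three successive cobordisms $D[p,\phi]+d(wC|v|^2)$, given by:

| | $v$ | $p$ | $\phi$ |
|---|---|---|---|
| (i) | $s-r(t)x$ | $x$ | $\chi(v)$ |
| (ii) | $s-x$ | $\varpi(x+r(t)v)$ | $\chi(v)$ |
| (iii) | $s-x$ | $\varpi(s)$ | $(1-r(t))\chi(v)+r(t)\chi(s-\varpi(s))$ |

The condition on $\phi$ holds in (i) and (ii), because the fibres of $p$ are transverse to $\{v=0\}$ and the ball is small. In (iii) we have $\chi(s-\varpi(s))\le\chi(v)$. Where this is strict and $0<r<1$, we have $\partial_t\phi\ne0$. Where equality holds, the two functions have the same differential. So the condition holds there too.

For $C\gg0$, the Legendrians of all three cobordisms miss $\Sigma\times T^*\mathbb R_t$. Suppose not, and take intersection points as $C\to\infty$. Vanishing of the $s$-momentum gives $|v|=O(1/C)$. So $\phi$ vanishes near these points, and $C|v|^2\to0$.

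Now restrict their covectors to the sections $\{v=\text{const}\}\cong X$. These restrictions lie in $\Lambda$, and on these sections $p$ converges to the identity in $C^1$. In the limit we obtain a point of the Legendrian of $D(c_0)$ lying in $\Sigma$. This contradicts Lemma 4.2 with $k=0$.

By Lemma 2.4, the three cobordisms are equivalences. Their first end is the object given by Lemma 4.2. Their last end is a finite object $(X\times L'')+dG$, where
$$L''=D[\varpi,\chi(s-\varpi(s))],\qquad G=wC|s-x|^2\ge0,$$
and $L''$ lies over a Euclidean base.

**Step 2: doubling again.** Apply Lemma 4.2 to $L''$, with $Z=X$ and a new value of $k$. This gives the first assertion of the proposition.

Here $W$ is homotopy equivalent to the fixed manifold $W_0=\{c_0\le1\}$, while $k$ is as large as we like. Let $\partial^+W\cong\mathrm{int}(W_0)\times S^{k-1}$ be the part of $\partial W$ where $\chi>0$. The inclusion $\partial^+W\to W$ is $(k-1)$-connected. For large $C$, the Legendrian embedding of $W$ sends $\partial^+W$ into $\{z>0\}$.

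**Step 3: surgery.** Suppose $B$ is finite. Up to homotopy, $B$ is obtained from $W_0$ by attaching finitely many cells of dimensions between $1$ and some $d$. Take $k\ge2d+5$. We attach corresponding handles to the Legendrian $W\subset J^1\mathbb R^m$, one at a time.

For a $j$-cell, represent its attaching map by an embedded sphere in $\partial^+W$. This sphere bounds a disc in the contractible set $\{z>0\}$. The composite $D^j\to B\to U/O$ extends $TW$ to a field of Lagrangian planes along the disc. The Stiefel manifold $V_j(\mathbb R^m)$ is highly connected, so the boundary inclusion of $TD^j$ in these planes extends over the disc.

Gromov's h-principle for subcritical isotropic embeddings [EM, §12.4] now gives an isotropic disc in $\{z>0\}$ with these formal data. The complementary planes thicken it to a Legendrian handle, over which the $B$-structure extends as prescribed. After the surgery, $\partial^+W\to W$ is still $d$-connected.

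The set $\Theta$ has dimension at most $m+2$, and $j\le m-2$. So we may make the interior of the disc disjoint from $\Theta$. The relative neighbourhood theorem then extends the contact chart from a neighbourhood of $\Theta$ over the handle.

Lower $c$ to a function $c'$ with $\{c'\le1\}=W\cup(\text{handle})$. For this, take $1-c'$ to be a smoothed maximum of $1-c$ and $\eta h$, where $h$ is a defining function for a thin handle. For small $\eta$, the cobordism $D((1-r)c+rc')$ lies in the chart. It is trivial except in a small neighbourhood of the disc, where $z>0$.

Multiply this cobordism by $X$ and add $d(wG)$. Since $G\ge0$, the Legendrian still misses $\Sigma\times T^*\mathbb R_t$, and Lemma 2.4 gives an equivalence. When all cells have been attached, $W\to B$ is a homotopy equivalence. ∎

## 5. Sheaves with coefficients in the cobordism category

Let $\mathcal D=\mathrm{Ind}\,\widehat{\mathsf{Lag}}_\Lambda(T^*X)$, and extend $Q$ to a colimit-preserving functor $\mathcal D\to\mathcal C$.

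**Proposition 5.1.** Suppose $B$ is a finite complex. Every finite object $L$ lies in the essential image of a colimit-preserving functor $S:\mathcal C\to\mathcal D$ with $QS\simeq\mathrm{id}$.

*Proof.* Take the normal form with $W\simeq B$. For $g$ on $Y=X\times\mathbb R^m$, put
$$E_g=(X\times D)+d(wg),$$
so that $L\simeq E_G$. Choose $C$ with $|z|\le C-2$ on the tube of $D$, and $|u|\le(C-2)w$ on its front. Then $E_g\simeq0$ whenever $g\le1-C$.

**Step 1: a cosheaf.** Let $O\subset Y\times\mathbb R$ be open and upward closed. Let $\mathcal G_O$ be the filtered poset of smooth functions $g$ that equal $-C-1$ outside a compact set and satisfy $\{-g\le z\le C\}\subset O$. Define
$$\Phi(O)=\operatorname*{colim}_{g\in\mathcal G_O}E_g\in\mathcal D.$$
This vanishes when $O\subset\{z>C-1\}$, and in particular for $O=\emptyset$. By compactness, $\Phi$ preserves directed unions.

We check Mayer–Vietoris. Let $g_{12}\le g_1,g_2\le g$ belong to the posets of $O_1\cap O_2$, $O_1$, $O_2$ and $O_1\cup O_2$ respectively. The two compact sets
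$$A_i=\{y:\ g(y)\ge-C,\ (y,-g(y))\notin O_i\}$$
are disjoint. Choose cutoff functions $\chi_i$ with disjoint supports, equal to $1$ on $A_i$, and put $\rho_i=\chi_i(g-g_i)$. Then
$$g_i\le g-\rho_i\in\mathcal G_{O_i},\qquad g_{12}\le g-\rho_1-\rho_2\in\mathcal G_{O_1\cap O_2}.$$
So the squares of Lemma 2.3(c) are cofinal, and the Mayer–Vietoris square of $\Phi$ is a pushout.

Thus $\Phi$ is a cosheaf. By (S6), $\Phi(O)=\Gamma_c(O;\mathbb F)$ for a $\mathcal D$-valued sheaf $\mathbb F$ on $Y\times\mathbb R$, which vanishes for $z>C-1$.

**Step 2: its microsupport.** Let $g>-C$ be smooth. The poset of $\{z>-g\}$ has a cofinal sequence $g^j$, where $g^j=g-1/j$ on larger and larger compact sets.

Let $g_t>-C$ be a monotone family that is constant outside a compact set $A$. Suppose $(X\times K)+j^1g_t$ misses $\Sigma$ over $A$. The same holds for $g_t^j$ when $j$ is large. By Lemma 2.4, $\Phi(\{z>-g_t\})$ is constant in $t$.

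The hypothesis says exactly that $j^1(-g_t)$ misses $(-\Lambda)\times K$ over $A$. So (S6) gives $ss(\mathbb F)\subset(-\Lambda)\times K$.

Likewise, Lemma 2.4 shows that $E_{G^j}\to E_G$ is an equivalence for large $j$. Hence
$$L\simeq\Phi(\{z>-G\})=\Gamma_c(\{-G<z\le C\};\mathbb F).\tag{3}$$
The last expression depends only on the class of $\mathbb F$ in the Tamarkin category.

**Step 3: the functor.** By (S3), (S4) and (S5), naturally in the coefficient category,
$$\mathcal T_{(-\Lambda)\times K}(Y;\mathcal D)=\mathrm{Sh}_\Lambda(X)\otimes\mu sh(W)\otimes\mathcal D=\mathrm{Fun}^L\big(\mathrm{Sh}_{-\Lambda}(X)\otimes\mathcal A_W,\mathcal D\big).$$
Since $W\simeq B$, the last category is $\mathrm{Fun}^L(\mathcal C,\mathcal D)$. Let $S$ be the functor corresponding to $\mathbb F$. Then $\mathbb F=S(\mathbb U)$, where $\mathbb U$ is the $\mathcal C$-valued object corresponding to $\mathrm{id}_{\mathcal C}$. Compactly supported sections commute with $S$. So (3) places $L$ in the essential image of $S$.

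**Step 4: it is a section.** The quantization $F_D$ is locally constant off the front, and zero for $w<2$. So it vanishes for $|u|\ge Cw$. For $w>3$ it is the pullback, under $z=u/w$, of a compactly supported sheaf $F^\infty\in\mathcal T_K(\mathbb R^m;R_B)$. By construction, the microlocalization of $F^\infty$ along the lower sheet is the functor $\mathcal A_W\to\mathcal A_B$.

For bounded $g$, evaluate (2) at a large value of $u$. Only $w>3$ contributes. The substitution $z=u/w-g$ turns integration over $w$ into integration over $z>-g$. Thus, naturally in $g$,
$$Q(E_g)=\ell\,\mathrm{pr}_!\big(1_{\{z>-g\}}\otimes F^\infty\big),\tag{4}$$
where $\mathrm{pr}:Y\times\mathbb R\to X$ is the projection.

Passing to colimits gives $\Gamma_c(O;Q\mathbb F)=\ell\,\mathrm{pr}_!(1_O\otimes F^\infty)$. So $Q\mathbb F$ is the external product of the kernel of $\ell$ with $F^\infty$. This product is $\mathbb U$, and hence $QS\simeq\mathrm{id}$. ∎

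## 6. Proofs of the theorems

### Theorem A

First suppose $B$ is finite, and write $L\simeq S(E)$ as in Proposition 5.1. Then $QL\simeq E$, with three consequences:

- $QL$ is compact, because $\mathrm{Hom}(E,-)$ is a retract of $\mathrm{Hom}(L,S-)$.
- If $QL\simeq0$, then $L\simeq0$.
- The map $\pi_0\mathrm{End}(L)\to\pi_0\mathrm{End}(QL)$ is surjective.

A general $B$ is a filtered colimit of connected finite complexes $B'$, and $R_B=\operatorname{colim}R_{B'}$. By Proposition 4.1, each finite object lifts to some $B'$. By (4), $Q$ commutes with base change on finite objects. The vanishing of a compact object, and any of its endomorphisms, are realized at a finite stage. So the three statements hold for all $B$.

Applying the third statement to $L_0\oplus L_1$ shows that $Q$ is full on homotopy categories.

Now let $f:L_0\to L_1$ satisfy $Qf=0$, and let $i:L_1\to\mathrm{cofib}(f)$ be the canonical map. Then $Qi$ has a retraction, which lifts to a morphism $e$. The cofibre of $ei$ is killed by $Q$, so $ei$ is invertible. Since $eif=0$, we get $f=0$. Applying this to all shifts, $Q$ is fully faithful.

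It remains to find generators in the image. Let $\rho:X\to(-1,1)$ be a negative constant outside a compact set, and consider
$$(X\times U)+d(w(\rho-1)),$$
where $U$ has legs at $z=\pm1$. This object is finite if $j^1\rho$ misses $\Lambda\times\{0\}$. That can be arranged by a small constant change in $\rho$, by Sard's theorem on the isotropic pieces of $\Lambda$. By (4), its image is a shift of $\ell((R_B)_{\{\rho>0\}})$. Such open sets exhaust every open subset of $X$, so these compact objects generate $\mathcal C$. ∎

### Theorem B

Take $X=\Lambda=pt$. Then $Q(pt)=R_B$, so $\mathcal E\simeq R_B$.

The Maslov class and $w_2$ detect $\pi_1(U/O)=\mathbb Z$ and $\pi_2(U/O)=\mathbb Z/2$. So the three structures correspond to the listed spaces $B$. Their loop spaces are a point, $BSO$ and $BO$, with Thom spectra $\mathbb S$, $MSO$ and $MO$.

Each of these is connective, with $\pi_0$ equal to $\mathbb Z$ or $\mathbb Z/2$. Hence every perfect module is a finite cell module, and lies in the image of $Q$. ∎

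### Theorem C

**Lemma 6.1.** Let $\Lambda$ be a relative core in a Liouville manifold. Let $\Lambda^+$ be its union with a compact Liouville domain containing the core. Suppose (M) holds for both. Then $\mathsf{Lag}_{\Lambda^+}\to\mathsf{Lag}_\Lambda$ is an equivalence.

*Proof.* Given $\delta$, a sufficiently long backward flow carries a uniform neighbourhood of $\Lambda^+_n$ into the $\delta$-neighbourhood of $\Lambda_n$. So for $\beta\gg0$, the flow $P\mapsto\beta P$ turns finite objects and non-characteristic simplices for $\Lambda$ into those for $\Lambda^+$.

For finite $L$, formula (1) gives a cobordism $L\to\beta L$. It is an equivalence, because $F$ is bounded near $\Lambda$. This proves essential surjectivity.

Now take a compact family of cobordisms between two $\Lambda^+$-finite objects. Rescale it using (1), with a factor that equals $1$ at both ends and rises to $\beta$ within the collars. Increasing $\beta$ from $1$ gives a homotopy with fixed ends. This homotopy preserves the $\Lambda^+$-non-characteristic families, and eventually makes every given family one of them. So the relative homotopy groups of the mapping spaces vanish. ∎

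Let $\dim M=2n$ and take $k\gg n$. By the definition of stabilization,
$$\mathsf{Lag}_\Lambda(M)=\mathsf{Lag}_{\Lambda\times\mathbb R^k}(M\times\mathbb C^k).$$
With the radial Liouville form on $\mathbb C^k$, the set $\Lambda\times\mathbb R^k$ is the relative core of a stop $\mathfrak f'$.

**Identifying the stabilization with a cotangent bundle.** Choose a compact $(n+k)$-manifold $X_0$ that thickens an $n$-dimensional spine of $M$, with stable tangent bundle the polarization. Add an open collar to obtain $X$.

Give $T^*X$ the Liouville field that is the sum of fibre dilation and the lift of a small outward vector field vanishing exactly on $X_0$. Its core is $X_0$, and it is homotopic to a subcritical Weinstein structure.

The manifolds $M\times\mathbb C^k$ and $T^*X$ are stable thickenings of the same complex, with the same polarized tangent bundle. So they are diffeomorphic compatibly with this structure. By the uniqueness of subcritical Weinstein structures [CE, Ch. 14 and Prop. 11.8], they are exact symplectomorphic, with Liouville forms agreeing at infinity and with homotopic polarizations.

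**Moving the stop.** The contact boundary of $T^*X$ is the union of $S^*X_0$ and a standard neighbourhood of the Legendrian $\partial X_0$. By general position we may assume that $\mathfrak f'$ misses $\partial X_0$. Dilating that neighbourhood then pushes $\mathfrak f'$ into $S^*(\mathrm{int}\,X_0)$. By analytic approximation we keep its image subanalytic. Put
$$\Lambda'=X_0\cup\mathrm{cone}(\mathfrak f')\subset T^*X.$$

The relative cores $\Lambda\times\mathbb R^k$ and $\Lambda'$ agree outside a compact set. They therefore have the same union with a large Liouville domain.

Property (M) holds for the transported metric. At infinity, it holds because it holds in $M\times\mathbb C^k$, and near the stop both Liouville fields are fibre dilation. On the remaining compact part it follows from continuity and attraction to the core. Two applications of Lemma 6.1 give
$$\mathsf{Lag}^B_\Lambda(M)\simeq\mathsf{Lag}^B_{\Lambda'}(T^*X).$$

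**Comparison with the Fukaya category.** For graded Pin branes, Theorem A identifies the idempotent completion with $\mathrm{Sh}_{-\Lambda'}(X;MSO)^c$. This category is $MSO$-linear, and its base change to $\mathbb Z$ is $\mathrm{Sh}_{-\Lambda'}(X;\mathbb Z)^c$.

By stabilization and deformation invariance [GPS1], $\mathrm{Perf}\,\mathcal W(M,\mathfrak f)$ is the perfect wrapped category of the Liouville manifold $T^*X$, stopped at $\mathfrak f'$. By stop removal, this is the quotient of the corresponding category of the cotangent sector by the fibres over $X\setminus X_0$. By [GPS2, Thm. 1.1], that quotient is $(\mathrm{Sh}_{\Lambda'}(X;\mathbb Z)^c)^{op}$. By (S5), it is $\mathrm{Sh}_{-\Lambda'}(X;\mathbb Z)^c$. ∎
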